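\documentclass[12pt]{amsart}

\usepackage{amssymb,amsthm,amsfonts,amsmath}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\theoremstyle{definition}
\newtheorem*{definition*}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OOO}{\mathcal{O}}
\newcommand{\MMM}{\mathcal{M}}
\newcommand{\PPP}{\mathcal{P}}

\newcommand{\Bim}{\operatorname{Bim}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\Res}{\operatorname{Res}}

\def \le {\leqslant}
\def \ge {\geqslant}


\title{Pluricanonical representations of compact complex manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that projective pluricanonical representations of arbitrary compact
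complex manifolds have finite image, which answers a question of Loginov and Shramov.
The same holds for dominant meromorphic selfmaps and for logarithmic forms.
\end{abstract}

\maketitle

\section{Introduction}

Pluricanonical forms are among the few tools for studying bimeromorphic selfmaps
that require no algebraicity assumptions. Let $X$ be a compact complex manifold
(all our manifolds are connected), and let $m$ be a positive integer such that
$H^0(X,mK_X)\neq 0$. The group $\Bim(X)$ of bimeromorphic selfmaps acts on this
space by pull-back. This action is the \emph{pluricanonical representation}, and
its projectivization is the \emph{projective pluricanonical representation}.
The latter describes the action of $\Bim(X)$ on the image of the $m$-canonical map,
and thus, for large and divisible $m$, on the base of the Iitaka fibration.
The classical result in this area goes back to P.~Deligne, I.~Nakamura and K.~Ueno.

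\begin{theorem}[{\cite{NU}, \cite[Theorem~14.10]{Ueno}}]
\label{theorem:DNU}
If $X$ is a Moishezon manifold, then the image of $\Bim(X)$ in
$\GL\big(H^0(X,mK_X)\big)$ is finite.
\end{theorem}

This fails already for three-dimensional complex tori, see \cite[Remark~14.6]{Ueno}.
So in general one can only expect the projective representation to have finite image.
N.~Nakayama and D.-Q.~Zhang proved that it does for manifolds bimeromorphic to
K\"ahler ones, see \cite[Corollary~2.4]{NZ}. Outside this class, finiteness is known
for surfaces (see \cite[Proposition~1.2]{PS}) and for manifolds of Kodaira dimension
$\varkappa(X)=\dim X-1$ (see \cite[Theorem~1.4]{LS}). For an arbitrary~$X$, it is
known that the finite subgroups of the image have bounded order,
see \cite[Theorem~1.4]{Loginov}. K.~Loginov and C.~Shramov asked
in \cite[Question~1.3]{LS} whether the image can be infinite.
We show that it cannot.

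\begin{theorem}\label{theorem:main}
For every compact complex manifold $X$, the image of $\Bim(X)$ in
$\PGL\big(H^0(X,mK_X)\big)$ is finite.
\end{theorem}

In fact, we allow the maps to be non-invertible and the forms to have poles.
A meromorphic $m$-canonical form $s$ on $X$ is called \emph{logarithmic}
(cf.~\cite{CLKT}) if there are a modification $\pi\colon X_1\to X$ with $X_1$ smooth
and a reduced simple normal crossing divisor $D$ on $X_1$, possibly empty, such that
$$
\pi^*s\in H^0\big(X_1,m(K_{X_1}+D)\big).
$$
Holomorphic forms are logarithmic, so Theorem~\ref{theorem:main} is a particular
case of the following assertion.

\begin{theorem}\label{theorem:log}
Let $X$ be a compact complex manifold, and let $V\neq 0$ be a finite-dimensional
vector space of logarithmic $m$-canonical forms on $X$. Let $\Gamma$ be the semigroup
of all dominant meromorphic maps $g\colon X\dashrightarrow X$ such that $g^*V\subset V$.
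\begin{itemize}
\item[(i)] The image of $\Gamma$ in $\PGL(V)$ is a finite group.
\item[(ii)] If $X$ is Moishezon, then the image of $\Gamma\cap\Bim(X)$ in $\GL(V)$ is finite.
\end{itemize}
\end{theorem}

One consequence is that the K\"ahler assumption can be removed
from \cite[Theorem~A]{NZ}.

\begin{corollary}\label{corollary:dynamics}
The dominant meromorphic selfmaps of a compact complex manifold $X$ act on the image
of every pluricanonical map through a finite group. In particular, if $\varkappa(X)>0$,
then there are $\varkappa(X)$ algebraically independent meromorphic functions on $X$
that are invariant under all such selfmaps.
\end{corollary}

Another consequence concerns pairs.

\begin{corollary}\label{corollary:pairs}
Let $X$ be a normal compact complex variety, and let $(X,\Delta)$ be a log canonical
pair such that $m(K_X+\Delta)$ is Cartier and $V=H^0\big(X,m(K_X+\Delta)\big)\neq 0$.
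Then the group of crepant bimeromorphic selfmaps of $(X,\Delta)$ has finite image
in $\PGL(V)$. If $X$ is Moishezon, then it has finite image in $\GL(V)$.
\end{corollary}

For projective $X$ and semiample $K_X+\Delta$ this is \cite[Theorem~1.1]{FG}; see
also \cite{HX}. It was extended to projective pairs with a good minimal model
in \cite{FX}. Thus the projective case of Corollary~\ref{corollary:pairs} can also be
deduced from the results recently announced in \cite{OA1} and \cite{OA2}.
Our proof does not use the minimal model program.

As in \cite[Proposition~2.3]{NZ}, we reduce the problem to a map $f\colon X\to\PP^1$
and observe that an infinite group acting on $\PP^1$ leaves room for at most two
singular points of any invariant structure. In \cite{NZ} this structure is a polarized
variation of Hodge structure, and the proof ends with the Schwarz lemma for period maps.
Neither is available to us. We use instead the direct image under $f$ of the measure
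$|s|^{2/m}$; this measure and the associated cyclic cover already appear in the proof
of Theorem~\ref{theorem:DNU}. The density of the direct image is the value of the
intersection form of a fiber on a holomorphically varying cohomology class.
This form may be indefinite, but all we need is that it has finite rank.
For a rotation invariant density, finiteness of the rank leads to a differential
equation with constant coefficients, and the solutions of such an equation cannot
satisfy the required integrability conditions.

Our method is specific to the complex numbers, and it says nothing about the analogous
problem in positive characteristic raised in \cite[Question~1.6]{LS}.

\section{Some measures on the complex line}
\label{section:measures}

This section introduces a class of measures on $\CC$ that have few symmetries, and shows
that direct images of pluricanonical measures belong to it.

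\begin{definition*}
A non-zero Borel measure $\mu$ on $\CC$ without atoms is \emph{tame} if the following
conditions hold.
\begin{itemize}
\item[(T1)] There is a finite set $S\subset\CC$ such that, near every point of
$\CC\setminus S$, the measure $\mu$ has a density of the form
$\sum_{i=1}^N p_i(t)\overline{q_i(t)}$ with respect to the Lebesgue measure,
where $p_i$ and $q_i$ are holomorphic.
\item[(T2)] For all $b\in\CC$ and $\varepsilon>0$, the function $|t-b|^\varepsilon$
is $\mu$-integrable near $b$.
\item[(T3)] The complement of some disc has finite measure.
\end{itemize}
\end{definition*}

\begin{lemma}\label{lemma:symmetries}
Let $\mu$ be a tame measure. Then the group $A$ of affine transformations $a$ of $\CC$
such that $a_*\mu$ is proportional to $\mu$ is finite.
\end{lemma}

\begin{proof}
Suppose that $A$ is infinite. Let $\Sigma$ be the set of points of $\CC$ that have no
neighborhood where $\mu$ has a real analytic density. This set is $A$-invariant, and it
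is finite by~(T1).

Assume first that $A$ contains a non-trivial translation $a$. Then $\Sigma$ is empty,
so $\mu(\CC)<\infty$ by~(T3). Comparing total masses we get $a_*\mu=\mu$.
This is impossible for a non-zero finite measure.

Thus $A$ contains no non-trivial translations. Then $A$ is commutative and has a fixed
point, which we may take to be $0$. So $A$ consists of maps $t\mapsto\lambda t$, and
$\Sigma\subset\{0\}$. In other words, $\mu$ has a real analytic density $\rho$ on $\CC^*$.

Assume that $|\lambda|>1$ for some element of $A$. Then the measures of the annuli
$\{|\lambda|^j\le |t|<|\lambda|^{j+1}\}$, $j\in\ZZ$, form a geometric progression $Mc^j$
with $0<M<\infty$ and $c>0$. Condition~(T3) gives $c<1$. Condition~(T2) gives
$|\lambda|^\varepsilon c>1$ for all $\varepsilon>0$, so that $c\ge 1$.
This is a contradiction.

It remains to consider the case when $A$ is a dense subgroup of the group of rotations.
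Some compact annulus centered at $0$ has finite positive measure, so $A$ preserves $\mu$.
By continuity, $\rho$ depends only on $|t|$. Put
$$
F(y)=e^y\rho(e^{y/2}),\qquad y\in\RR.
$$
This is a non-zero real analytic function, and the direct image of $\mu$ under the map
$t\mapsto\log|t|^2$ is proportional to $F(y)\,dy$. By (T2) and (T3) we have
\begin{equation}\label{eq:growth}
\int_0^\infty |F(y)|\,dy<\infty,\qquad
\int_{-\infty}^0 e^{\varepsilon y}|F(y)|\,dy<\infty
\quad\text{for all }\varepsilon>0.
\end{equation}

Choose $w_0\in\RR$ with $e^{w_0}\notin S$. By (T1), for complex $w$ close to $w_0$ one has
$$
F(w+\bar w)=|e^w|^2\rho(e^w)=\sum_{i=1}^N P_i(w)\overline{Q_i(w)},
$$
where $P_i$ and $Q_i$ are holomorphic. Extend $F$ to a holomorphic function near $2w_0$.
Then
$$
F(w+u)=\sum_{i=1}^N P_i(w)\overline{Q_i(\bar u)}
$$
near the point $(w_0,w_0)\in\CC^2$, because both sides are holomorphic in $(w,u)$ and
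agree on the real plane $u=\bar w$. This is the classical functional equation of
Levi-Civita. Differentiating it in $u$ at $u=w_0$, we see that all the functions
$F^{(j)}(w+w_0)$ lie in the span of $P_1,\ldots,P_N$. Hence $F$ satisfies a non-trivial
linear differential equation with constant coefficients near $2w_0$, and by analyticity
it does so on the whole of $\RR$.

Therefore, the complex vector space spanned by the translates of $F$ is
finite-dimensional. Being translation invariant, it is preserved by $d/dy$, so it contains
a function $e^{\alpha y}$ with $\alpha\in\CC$. Conditions~\eqref{eq:growth} are inherited
by finite linear combinations of translates. For $e^{\alpha y}$, the first of them says
that $\operatorname{Re}\alpha<0$, and the second says that $\operatorname{Re}\alpha\ge 0$.
This contradiction proves the lemma.
\end{proof}

Let $\sigma$ be a meromorphic $m$-canonical form on a complex manifold of dimension $r$.
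If $\sigma=\varphi\cdot(dz_1\wedge\ldots\wedge dz_r)^m$ in local coordinates, we
let $|\sigma|^{2/m}$ be the Lebesgue measure multiplied by $|\varphi|^{2/m}$. This does not
depend on the coordinates. If $\tau$ is a surjective holomorphic map between compact
manifolds of dimension $r$, then
\begin{equation}\label{eq:degree}
\tau_*|\tau^*\sigma|^{2/m}=\deg(\tau)\,|\sigma|^{2/m}.
\end{equation}
Here and below we freely use resolution of singularities, of meromorphic maps and of
divisors on compact complex spaces, see \cite{BM}.

\begin{lemma}\label{lemma:cover}
Let $\sigma\neq 0$ be a meromorphic $m$-canonical form on a compact complex manifold $Z$
of dimension $r\ge 1$. Then there are a compact complex manifold $Y$ of dimension $r$,
a surjective holomorphic map $\tau\colon Y\to Z$, and a meromorphic $r$-form $\omega$
on $Y$ such that $\tau^*\sigma=\omega^m$. The form $\omega$ is holomorphic over every
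open subset of $Z$ where the measure $|\sigma|^{2/m}$ is locally finite.
\end{lemma}

\begin{proof}
The equation $v^m=\sigma$ defines a hypersurface in the $\PP^1$-bundle that compactifies
the total space of $K_Z$. Let $Y$ be a resolution of one of its irreducible components
dominating $Z$, and let $\omega$ be the pull-back of the tautological $r$-form.
The last assertion follows from~\eqref{eq:degree}, since a locally square integrable
meromorphic form of top degree is holomorphic.
\end{proof}

Given a holomorphic map $f$ to $\PP^1$, we call an irreducible subvariety
\emph{horizontal} if $f$ is not constant on it.

\begin{lemma}\label{lemma:tame}
Let $Z$ be a compact complex manifold, let $B$ be a reduced simple normal crossing divisor
on $Z$, and let $f\colon Z\to\PP^1$ be a non-constant holomorphic map. Let $\sigma\neq 0$ be
a form such that both $\sigma$ and $f\sigma$ belong to $H^0\big(Z,m(K_Z+B)\big)$. Suppose
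that the order of the pole of $\sigma$ along every horizontal component of $B$ is less
than $m$. Then $\mu=f_*|\sigma|^{2/m}$ is a tame measure on $\CC$.
\end{lemma}

\begin{proof}
The fibers of $f$ have measure zero. So $\mu$ is a non-zero measure on $\CC$ without atoms.

Let $z$ be a point with $f(z)=b\in\CC$. Choose local coordinates at $z$ in which $B$ is
given by $x_1\cdots x_l=0$. For each $i\le l$, either $\sigma$ has a pole of order at most
$m-1$ along $\{x_i=0\}$, or $x_i$ divides $f-b$. Hence near $z$ the density of
$|f-b|^\varepsilon|\sigma|^{2/m}$ is bounded by a multiple of the integrable function
$$
|x_1\cdots x_l|^{-2+\delta},\qquad \delta=\min(\varepsilon,2/m).
$$
Since $f$ is proper, this proves~(T2). The form $f\sigma$ has the same orders as $\sigma$
along the horizontal components of $B$. So the same estimate applies to $f\sigma$ and to
the function $1/f$ near the fiber $f^{-1}(\infty)$. For $\varepsilon=2/m$ it shows that
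$|\sigma|^{2/m}$ is finite on a neighborhood of this fiber, which is~(T3).

To prove (T1), take $\tau\colon Y\to Z$ and $\omega$ as in Lemma~\ref{lemma:cover}, and
put $q=f\circ\tau$ and $r=\dim Y$. By \eqref{eq:degree}, the measure $\mu$ is proportional
to $q_*|\omega|^2$. Let $S\subset\CC$ be the finite set that consists of the critical values
of $q$ and of the images of the non-horizontal components of $B$ lying in $\CC$.
Over $\CC\setminus S$ the measure $|\sigma|^{2/m}$ is locally finite, and thus $\omega$
is holomorphic there.

Let $U\subset\CC\setminus S$ be a disc. By Ehresmann's theorem, there is a diffeomorphism
$q^{-1}(U)\cong U\times M$ over $U$, where $M$ is a compact oriented real manifold, not
necessarily connected. For $t\in U$, let $\eta_t$ be the restriction of the relative form
$\omega/dq$ to the fiber $q^{-1}(t)$. It is a holomorphic form of top degree on this fiber,
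so it is closed and defines a class $[\eta_t]\in H^{r-1}(M,\CC)$.

This class depends holomorphically on $t$. Indeed, let $\gamma$ be a smooth
$(r-1)$-cycle in $M$, and let $T\subset U$ be a triangle. Since $d\omega=0$, we have
$$
\int_{\partial T}\Big(\int_\gamma\eta_t\Big)dt=\pm\int_{\partial T\times\gamma}\omega=0,
$$
and Morera's theorem applies. Thus $[\eta_t]=\sum p_i(t)\,\xi_i$, where $\xi_1,\ldots,\xi_N$
is a basis of $H^{r-1}(M,\RR)$ and the functions $p_i$ are holomorphic on $U$. By Fubini's
theorem, the density of $q_*|\omega|^2$ on $U$ is a constant multiple of
$$
\int_M\eta_t\wedge\overline{\eta_t}
=\sum_{i,j}p_i(t)\overline{p_j(t)}\int_M\xi_i\cup\xi_j.
$$
This has the form required in~(T1).
\end{proof}

\section{Some properties of residues}
\label{section:residues}

This section describes how residues of logarithmic forms behave under pull-back.
The arguments are of a standard kind, cf.~\cite{CLKT} and \cite[Lemma~2.16]{FG}.
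They are not needed for Theorem~\ref{theorem:main}, in whose proof all the divisors
below can be taken to be empty.

Let $X$ be a compact complex manifold of dimension $n$, and let $D$ be a reduced simple
normal crossing divisor on $X$. A \emph{stratum} of codimension $k$ is a connected component
$Z$ of an intersection of $k$ distinct components of $D$. We regard $X$ itself as the
stratum of codimension~$0$. The components of $D$ that do not contain $Z$ cut out a simple
normal crossing divisor $D_Z$ on $Z$.

Let $s\in H^0\big(X,m(K_X+D)\big)$. Choose local coordinates in which the components of $D$
containing $Z$ are given by $x_1=0,\ldots,x_k=0$, and write
\begin{equation}\label{eq:local}
s=\varphi\,\theta^m,\qquad
\theta=\frac{dx_1}{x_1}\wedge\ldots\wedge\frac{dx_k}{x_k}\wedge dx_{k+1}\wedge\ldots\wedge dx_n.
\end{equation}
The local expressions $\varphi|_Z\cdot(dx_{k+1}\wedge\ldots\wedge dx_n)^m$ define the
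\emph{residue}
$$
\Res_Z s\in H^0\big(Z,m(K_Z+D_Z)\big).
$$
Its sign may depend on the order of the components of $D$, which will not matter. Every
component $W$ of $D_Z$ is a stratum of codimension $k+1$, and $\Res_W s=0$ if and only if
the order of the pole of $\Res_Z s$ along $W$ is less than~$m$.

\begin{lemma}\label{lemma:residue}
Let $h\colon X'\to X$ be a surjective holomorphic map of compact complex manifolds of
dimension $n$. Let $D'$ be a reduced simple normal crossing divisor on $X'$ that contains
$h^{-1}(D)$. Then the form $s'=h^*s$ belongs to $H^0\big(X',m(K_{X'}+D')\big)$.

Moreover, let $Z'\subset X'$ be a stratum of codimension $k'$ with $\Res_{Z'}s'\neq 0$.
Let $Z\subset X$ be the smallest stratum containing $h(Z')$, and let $k$ be its codimension.
Then $\Res_Z s\neq 0$ and $k\ge k'$. If $k=k'$, then $h$ induces a surjective map
$h_Z\colon Z'\to Z$, and for some non-zero integer $e$ one has
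$$
\Res_{Z'}s'=\pm e^m\,h_Z^*\Res_Z s.
$$
\end{lemma}

\begin{proof}
The pull-back of a local equation of a component of $D$ is a unit times a monomial in the
local equations of the components of $D'$. This implies the first assertion.

Take a general point $z'\in Z'$. Then $z'\notin D'_{Z'}$ and $h(z')\notin D_Z$. So
near $h(z')$ we can write $s$ as in \eqref{eq:local} with a holomorphic function $\varphi$.
Choose coordinates $y_1,\ldots,y_n$ at $z'$ in which $D'$ is given by $y_1\cdots y_{k'}=0$,
and let $\theta'$ be the corresponding analog of $\theta$. We have
\begin{equation}\label{eq:monomial}
h^*x_i=u_i\prod_{j=1}^{k'}y_j^{e_{ij}},\qquad 1\le i\le k,
\end{equation}
where the $u_i$ are units. Consider the matrix whose rows express the pull-backs of the $n$
factors of $\theta$ through the $n$ factors of $\theta'$. Its entries are holomorphic,
and $h^*\theta=J\theta'$, where $J$ is its determinant. On $Z'$ this matrix takes the form
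$$
\begin{pmatrix} (e_{ij}) & * \\ 0 & C \end{pmatrix}.
$$
Here $(e_{ij})$ has $k$ rows and $k'$ columns, and $C$ is the Jacobian matrix of the
map $Z'\to Z$. The residue of $s'$ equals
$$
\big((\varphi\circ h)\,J^m\big)\big|_{Z'}\cdot(dy_{k'+1}\wedge\ldots\wedge dy_n)^m.
$$
Since it is non-zero, neither $\varphi|_Z$ nor $J|_{Z'}$ vanishes identically. The first
fact means that $\Res_Z s\neq 0$. The second implies that the columns of $(e_{ij})$ are
linearly independent, so that $k\ge k'$.

If $k=k'$, then $J|_{Z'}=e\det C$, where $e=\det(e_{ij})$. Hence $e\neq 0$, and the proper
map $Z'\to Z$ is generically of maximal rank, and so is surjective. The formula for the
residue holds near $z'$, and therefore it holds everywhere.
\end{proof}

\begin{remark}\label{remark:model}
By the first assertion of Lemma~\ref{lemma:residue}, any finite collection of logarithmic
$m$-canonical forms on $X$ lies in $H^0\big(X_1,m(K_{X_1}+D)\big)$ for a single pair
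$(X_1,D)$. In addition, $X_1$ can be chosen to dominate any given modification of $X$.
\end{remark}

\begin{lemma}\label{lemma:birational}
In the notation of Lemma~\ref{lemma:residue}, suppose that $X$ and $X'$ are projective,
$h$ is birational, and $k=k'$. Then $e=\pm1$, and $h_Z$ is birational.
\end{lemma}

\begin{proof}
We may assume that $k>0$. Let $\OOO\subset\OOO'$ be the local rings of $Z$ and $Z'$ in the
common field $K$ of rational functions. Choose the equations $x_1,\ldots,x_k$ in $\OOO$ and
$y_1,\ldots,y_k$ in $\OOO'$. They are regular systems of parameters, and
\eqref{eq:monomial} holds with units $u_i$ of $\OOO'$. Let $v$ be the lexicographic monomial
valuation of $K$ associated with $y_1,\ldots,y_k$. Its value group is $\ZZ^k$, its residue
field is $\CC(Z')$, and the values $v(x_i)$ are the rows of $(e_{ij})$. In particular,
distinct monomials in the $x_i$ have distinct values.

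Every non-zero $\psi\in\OOO$ is a finite sum of distinct monomials in the $x_i$ whose
coefficients are units of $\OOO$. To see this, expand $\psi$ in the completion of $\OOO$
and take the monomials of the expansion that are minimal with respect to divisibility.
Exactly one term of such a sum has the smallest value. Hence every element of $K^*$ can
be written as $u\,x^\alpha(1+w)$, where $u\in\OOO^*$, $\alpha\in\ZZ^k$, and $v(w)>0$.
Thus the $v(x_i)$ generate $\ZZ^k$, and the residue field of $v$ is $\CC(Z)$.
This means that $e=\pm 1$ and $\CC(Z)=\CC(Z')$.
\end{proof}

\section{Proof of Theorem~\ref{theorem:log}}

We now prove Theorem~\ref{theorem:log} and its corollaries. The main step is the case
of a pencil of forms.

\begin{lemma}\label{lemma:pencil}
Let $X$ be a compact complex manifold, let $s\neq 0$ be a logarithmic $m$-canonical form,
and let $f$ be a non-constant meromorphic function such that $fs$ is also logarithmic.
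Let $A$ be the set of affine transformations $a$ of $\CC$ for which there is a dominant
meromorphic map $g\colon X\dashrightarrow X$ with
$$
g^*s\in\CC^*\cdot s,\qquad f\circ g=a\circ f.
$$
Then $A$ is finite.
\end{lemma}

\begin{proof}
By a \emph{model} we mean a smooth modification $X_1$ of $X$ together with a reduced simple
normal crossing divisor $D$ such that $f$ defines a holomorphic map $X_1\to\PP^1$, and both
$s$ and $fs$ lie in $H^0\big(X_1,m(K_{X_1}+D)\big)$. Models exist by
Remark~\ref{remark:model}.

Call a stratum $Z$ of a model \emph{essential} if it is horizontal and $\Res_Z s\neq 0$.
For instance, $X_1$ is essential. Let $d$ be the largest codimension of an essential stratum.
For every essential stratum $Z$ of codimension $d$ put
$$
\mu_Z=(f|_Z)_*|\Res_Z s|^{2/m}.
$$
By the maximality of $d$, the order of the pole of $\Res_Z s$ along every horizontal
component of $D_Z$ is less than $m$. Also, $f|_Z\cdot\Res_Z s=\Res_Z(fs)$ is a section
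of $m(K_Z+D_Z)$. So $\mu_Z$ is tame by Lemma~\ref{lemma:tame}. Let $\MMM$ be the set of
classes of the measures $\mu_Z$ up to positive factors. It is finite and non-empty.

Let $h\colon X'\to X_1$ and $D'$ be as in Lemma~\ref{lemma:residue}. Define $d'$ and $\MMM'$
in the same way, using $(X',D')$, the form $h^*s$, and the map $f\circ h$. If $Z'\subset X'$
is essential, then by Lemma~\ref{lemma:residue} the smallest stratum $Z$ containing $h(Z')$
is essential as well, and its codimension is at least that of $Z'$. If $Z'$ has
codimension~$d$, then so does $Z$, and \eqref{eq:degree} gives
$\mu_{Z'}=e^2\deg(h_Z)\,\mu_Z$. Hence
\begin{equation}\label{eq:monotone}
d'\le d,\qquad\text{and if } d'=d,\text{ then }\MMM'\subset\MMM.
\end{equation}

Choose a model $(X_1,D)$ for which the pair $(d,|\MMM|)$ is lexicographically minimal.
Take $a\in A$, and regard the corresponding map $g$ as a selfmap of $X_1$. There is a smooth
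modification $\pi\colon X'\to X_1$ such that $h=g\circ\pi$ is holomorphic and
$\pi^{-1}(D)\cup h^{-1}(D)$ is contained in a reduced simple normal crossing divisor $D'$.
Then $(X',D')$ is a model as well. By \eqref{eq:monotone} applied to $\pi$ and by minimality,
the data $(\pi^*s,\,f\circ\pi)$ have the same invariants $d$ and $\MMM$ as $(s,f)$.
On the other hand, $h^*s$ is proportional to $\pi^*s$, and $f\circ h=a\circ f\circ\pi$.
So the data $(h^*s,\,f\circ h)$ have the invariants $d$ and $a_*\MMM$. Now
\eqref{eq:monotone} applied to $h$ shows that $a_*\MMM\subset\MMM$.

Since $\MMM$ is finite, we have $a_*\MMM=\MMM$. Thus the group generated by $A$ acts
on the finite set $\MMM$. The stabilizers of this action are finite by
Lemma~\ref{lemma:symmetries}, and so the group itself is finite.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:log}\textup{(i)}]
For $g\in\Gamma$ the operator $g^*$ on $V$ is injective, and thus invertible.
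Let $G\subset\PGL(V)$ be the semigroup formed by the classes of these operators.

Suppose that the class of some $g^*$ has infinite order. By the Jordan normal form,
there are linearly independent $s,s_1\in V$ and a constant $c\in\CC^*$ such that
$g^*s=cs$ and either
$$
g^*s_1=c(s_1+s)\qquad\text{or}\qquad g^*s_1=c\lambda s_1,
$$
where $\lambda\in\CC^*$ is not a root of unity. Then $f=s_1/s$ is a non-constant meromorphic
function, and $f\circ g$ equals $f+1$ or $\lambda f$. The iterates of $g$ contradict
Lemma~\ref{lemma:pencil}.

Therefore, $G$ is a torsion group. Suppose that it is infinite. By Schur's theorem, a torsion
subgroup of a complex linear group has an abelian subgroup of finite index, see
\cite[Theorem~36.14]{CR}. The identity component of the Zariski closure of such a subgroup
of $G$ is a torus. Every torus in $\PGL(V)$ is diagonal in a suitable basis. Thus $G$ has an
infinite subgroup that is diagonal in some basis $s_0,\ldots,s_l$ of $V$. For some $i$, this
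subgroup multiplies the function $f=s_i/s_0$ by infinitely many different constants.
This again contradicts Lemma~\ref{lemma:pencil}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:log}\textup{(ii)}]
Fix a non-zero $s\in V$. By assertion (i), it is enough to show that the group
$$
\Lambda=\{c\in\CC^*\mid g^*s=cs\text{ for some }g\in\Bim(X)\}
$$
is finite. Every Moishezon manifold has a smooth projective modification,
see \cite{Moishezon}. So we may work with projective pairs $(X_1,D)$ such that
$s\in H^0\big(X_1,m(K_{X_1}+D)\big)$.

For such a pair, let $d$ be the largest codimension of a stratum $Z$ with $\Res_Z s\neq 0$.
Let $\PPP$ be the finite set of classes of the pairs $(Z,\Res_Z s)$, where $Z$ runs over such
strata of codimension $d$. Here two pairs are identified if there is a birational map between
the varieties that matches the forms up to sign. The group $\CC^*$ acts on the set of all
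classes by rescaling the form. Lemmas~\ref{lemma:residue} and~\ref{lemma:birational} show
that \eqref{eq:monotone} holds for birational morphisms $h$, with $\PPP$ in place of $\MMM$.

As in the proof of Lemma~\ref{lemma:pencil}, choose $(X_1,D)$ with minimal $(d,|\PPP|)$.
If $g^*s=cs$ for a birational map $g$, then a resolution of $g$ shows that
$c\,\PPP\subset\PPP$. Hence a subgroup $\Lambda_0\subset\Lambda$ of finite index fixes the
class of a pair $(Z,\sigma)$, where $\sigma=\Res_Z s$. This means that for every
$c\in\Lambda_0$ there is $\gamma\in\Bim(Z)$ with $\gamma^*\sigma=\pm c\sigma$.
If $Z$ is a point, then $c=\pm 1$, and we are done.

Let $\dim Z>0$. By the maximality of $d$, all the poles of $\sigma$ have order less than~$m$,
so the measure $|\sigma|^{2/m}$ is finite. Thus the form $\omega$ on the cover $Y$ constructed
in Lemma~\ref{lemma:cover} is holomorphic. Write $\sigma=\varphi\eta^m$, where $\eta$ is a
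rational form of top degree on $Z$. Then $\CC(Y)=\CC(Z)(\psi)$, where $\psi^m=\varphi$
and $\omega=\psi\eta$. Put $J=\gamma^*\eta/\eta$, so that $\gamma^*\varphi=\pm c\varphi/J^m$.
Extend $\gamma^*$ to an embedding of $\CC(Y)$ into its algebraic closure. It takes $\psi$ to
$\lambda\psi/J$ for some $\lambda$ with $\lambda^m=\pm c$, and so it is an automorphism
of $\CC(Y)$. We obtain a birational selfmap of $Y$ that multiplies $\omega$ by $\lambda$.
By Theorem~\ref{theorem:DNU}, there are only finitely many such $\lambda$.
Hence $\Lambda_0$ and $\Lambda$ are finite.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:main} and Corollary~\ref{corollary:dynamics}]
A meromorphic selfmap of $X$ is holomorphic outside a subset of codimension at least $2$.
So by Hartogs' theorem every dominant selfmap preserves $V=H^0(X,mK_X)$, and
Theorem~\ref{theorem:log}(i) applies. The $m$-canonical map $X\dashrightarrow W_m$ is
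equivariant with respect to the resulting finite group $G$. If $\dim W_m=\varkappa(X)$,
then the field $\CC(W_m)^G$ has transcendence degree $\varkappa(X)$, and its elements give
the required invariant functions.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corollary:pairs}]
Let $X_1\to X$ be a log resolution, and let $(X_1,\Delta_1)$ be the log pull-back of
$(X,\Delta)$. The coefficients of $\Delta_1$ do not exceed $1$. Hence
$V=H^0\big(X_1,m(K_{X_1}+\Delta_1)\big)$ consists of logarithmic forms. Crepant bimeromorphic
selfmaps preserve $V$, so we can apply Theorem~\ref{theorem:log} to $X_1$.
\end{proof}

\begin{remark}
The assumptions of Theorem~\ref{theorem:log} cannot be dropped. The maps $t\mapsto\lambda t$
of $\PP^1$ preserve the span of $dt/t$ and $dt$ and act on its projectivization faithfully;
here $dt$ is not logarithmic. Assertion (ii) fails for non-Moishezon manifolds by
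\cite[Remark~14.6]{Ueno}, and it fails for non-invertible maps, as the multiplication
by $2$ on an elliptic curve shows.
\end{remark}

\end{document}
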